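\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Billiards integrable near the boundary]
{Rigidity of convex billiards integrable near the boundary
on the Hemisphere and Hyperbolic Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study convex billiards on surfaces of constant curvature which have an
analytic first integral in an arbitrarily thin neighbourhood of the boundary.
We prove that the table is an ellipse, unless its curvature, as a function of
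the Lazutkin parameter, has a natural boundary with no finite non-zero angular
limit. This gives the analytic Birkhoff--Poritsky conjecture for all tables
with an algebraic, entire or meromorphic parametrization. No symmetry,
closeness to an ellipse or polynomiality of the integral is assumed. The proof
also covers outer billiards.
\end{abstract}

\maketitle

\section{Introduction and the results}

Let $S$ be the hemisphere or the hyperbolic plane, and let $\gamma\subset S$ be
a real-analytic simple closed curve with geodesic curvature $k>0$. The billiard
map acts on pairs consisting of a point of $\gamma$ and an angle of reflection
$\phi$. We call the billiard \emph{integrable near the boundary} if it has a
non-constant first integral which is real-analytic on
$\gamma\times[0,\epsilon)$ for some $\epsilon>0$. Ellipses, that is, ovals of
conics in the projective model of $S$, have this property \cite{V}. The
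Birkhoff--Poritsky conjecture predicts that no other curve has it.

Two cases have been settled on $S$. Bialy \cite{B2}, extending \cite{B1}, showed
that if the whole phase cylinder is foliated by non-contractible invariant
curves, then $\gamma$ is a circle. Bialy and Mironov \cite{BM1} and Glutsyuk
\cite{G1} proved the conjecture for integrals polynomial in the velocity. Much
more is known in the Euclidean plane. There are the local theorems
\cite{ADK,KS,Ko,Hu}, the centrally symmetric case \cite{BM2}, and the recent
solution of the near-boundary conjecture in the preprints \cite{O1,O2}.

We treat arbitrary analytic integrals on $S$, defined only near the boundary.
Let $s$ be the Lazutkin parameter on $\gamma$: the form $ds$ is proportional to
$k^{2/3}$ times arc length, and $s$ has period $1$.

\begin{theorem}\label{main}
Suppose that the billiard in $\gamma$ is integrable near the boundary and that
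$\gamma$ is not an ellipse. Then there is a finite $R$ such that $k^{2/3}$
extends holomorphically to the strip $|\Im s|<R$ and has a finite non-zero
angular limit at no boundary point of this strip.
\end{theorem}

In particular $k^{2/3}$ cannot be continued across any boundary point, and by
the theorems of Fatou and Privalov it is unbounded near each of them. Curves
given by explicit formulas of the following kind never behave in this way.

\begin{corollary}\label{finite}
Let $\gamma$ lie in the image of a holomorphic map $X\to\C P^2$, where $X$ is a
compact Riemann surface with finitely many points removed. If the billiard is
integrable near the boundary, then $\gamma$ is an ellipse.
\end{corollary}

This covers algebraic ovals and curves parametrized by functions meromorphic in
$\C$. An example is any oval whose radius in geodesic polar coordinates is a
trigonometric polynomial. The next statement needs no assumption on analytic
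continuation.

\begin{corollary}\label{stable}
Let $\gamma_n$ be tables on surfaces of constant curvature $K_n\to K$, with
first integrals $\phi^2f_n$. Suppose that, uniformly in fixed complex
neighbourhoods, $\gamma_n$ converges in a projective chart to a table $\gamma$,
and $f_n$ converges to a nowhere vanishing function. Assume that $\gamma$ is a
non-circular ellipse, or that $K=0$ and $\gamma$ is not a circle. Then
$\gamma_n$ is an ellipse for all large $n$.
\end{corollary}

We add three comments.

1. We do not prove the full conjecture. The behaviour described in
Theorem~\ref{main} is not excluded here, and we assume an analytic integral
rather than a continuous foliation.

2. Theorem~\ref{main} is a case of Theorem~\ref{general} below. The latter
applies equally to outer billiards on the sphere, the hyperbolic plane and the
Euclidean plane.

3. The plan of Sections 4 and 5 comes from the planar work \cite{O2}. There,
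finite chains of reflections are shown to be determined algebraically by the
jets of their ends, by a scaling in which the impacts coalesce. This is used to
pass from local to global continuation, and singularities of the normal are
shown to force an ellipse. We give self-contained proofs of such statements for
an arbitrary quadric. Complex singularities were used earlier in \cite{KS}, and
homogeneous models of singular points in \cite{G1,G2}. The main theorem of
\cite{O1} is used only for the case $K=0$ of Corollary~\ref{stable}.

Section 2 describes the reflection law and its normal form. In Section 3 the
normal form is continued to the complex domain. Section 4 shows that
continuation across one boundary point gives meromorphic continuation across
all of them. Rigidity is then proved for tables with a pole in Section 5 and for
entire tables in Section 6. The corollaries are derived in Section 7.

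\section{Reflection law and normal form}

Let $Q$ be a non-zero real quadratic form on $\R^3$, extended bilinearly to
$\C^3$, and let $\Sigma=\{Q=1\}$. From now on a \emph{table} is a real-analytic
curve $N:\R/\Z\to\Sigma$ for which $\det(N,N',N'')$ is a non-zero constant. We
normalize the determinant so that this constant is $1$. Put $p=Q(N')$.
Differentiating $Q(N)=1$ and computing the Gram determinant of $N,N',N''$, we
get, for some function $\kappa$,
\begin{equation}\label{ode}
N'''=-\kappa N'-\tfrac32p'N,\qquad
4p^2(\kappa-p)=p'^2-2pp''+4\det Q .
\end{equation}
For small $\lambda$ put
$$P_\pm(s,\lambda)=\mu N(s)\pm\lambda N'(s),\qquad \mu=\sqrt{1-p(s)\lambda^2}.$$
The billiard map $T(s,\lambda)=(s',\lambda')$ is defined by
\begin{equation}\label{law}
\mu N(s)+\lambda N'(s)=\mu'N(s')-\lambda'N'(s'),\qquad s'\approx s+2\lambda .
\end{equation}
The table is \emph{integrable} if $T$ has a non-constant analytic first integral
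near $\lambda=0$.

If $Q=X_1^2+X_2^2+KX_3^2$, then $\Sigma$ is the space of oriented geodesics on
the surface of curvature $K$. Let $N$ be the family of geodesics tangent to
$\gamma$. Then $s$ is the Lazutkin parameter, $p$ is a constant multiple of
$k^{2/3}$, and $\mu=\cos\phi$. The points $P_-$ and $P_+$ are the incoming and
outgoing chords. If instead $\Sigma$ is itself the sphere, the hyperboloid or
the plane $X_1^2=1$, then $T$ is the outer billiard about $N$.

Let $|\Im s|<R$ be the largest strip in which $N$ is holomorphic. By
\eqref{ode} it is also the largest strip for the pair $(\kappa,p)$. Call a
boundary point of the strip \emph{tame} if
$(R-|\Im s|)^2(|\kappa|+|p|)$ has angular limit $0$ there.

\begin{theorem}\label{general}
Let $N$ be an integrable table. If $R=\infty$, or if the strip has a tame
boundary point, then the projectivization $[N]$ is a conic.
\end{theorem}

If $p$ has a finite non-zero angular limit at a point, then this point is tame,
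by the Cauchy estimates and \eqref{ode}. So Theorem~\ref{main} follows. Since
$N$ is real, it is enough to consider the upper boundary line.

Regard \eqref{law} as three equations for $s',\lambda',\mu'$. Their Jacobian is
$\pm\lambda'$. Written in the frame $N,N',N''$ at $s$, they depend on the table
only through $\kappa$ and $p$. If $\kappa=\omega^2$ and $p$ are constant, they
have the solution
\begin{equation}\label{frozen}
\lambda'=\lambda,\quad \mu'=\mu,\quad s'=s+\theta/\omega,\qquad
\tan(\theta/2)=\omega\lambda/\mu .
\end{equation}
Below, $c$ and $C$ denote small and large positive constants.

\begin{lemma}\label{local}
Let $|\kappa|+|p|\le\Lambda^2$ in the disc of radius $\ell$ about $s$, and let
$|\lambda|\le c\min(\ell,1/\Lambda)$. Then $T^{\pm1}$ are holomorphic at
$(s,\lambda)$, and with absolute constants
$$|s'-s\mp2\lambda|\le C|\lambda|^3\Lambda^2,\qquad
|\lambda'-\lambda|\le C|\lambda|^4\Lambda^2/\ell .$$
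\end{lemma}

\begin{proof}
Measure the distance from $s$ in units of $\lambda$. Then $\lambda$ becomes
$1$. On the disc of radius $4$ the coefficients become
$O(|\lambda|^2\Lambda^2)$, and they differ from constants by
$O(|\lambda|^3\Lambda^2/\ell)$. For zero coefficients, \eqref{law} has the
non-degenerate solution $s'=s+2$, $\lambda'=1$. Apply the implicit function
theorem with the coefficients as parameters. This gives the first inequality,
and comparison with \eqref{frozen} gives the second.
\end{proof}

\begin{lemma}\label{normal}
For an integrable table there is a real-analytic change of coordinates
$H(x,t)=(s,\lambda)$ near $\lambda=0$, commuting with translation by $1$, such
that $s=x+O(t^2)$ is even in $t$, $\lambda=t/2+O(t^3)$ is odd, and
\begin{equation}\label{conj}
H(x+t,t)=T(H(x,t)),
\end{equation}
\begin{equation}\label{area}
\frac\lambda\mu\,d\lambda\wedge ds=J(t)\,dt\wedge dx,\qquad J(t)=t/4+O(t^3).
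\end{equation}
\end{lemma}

\begin{proof}
Both $P_+$ and $P_-$ pull the area form $\det(X,\cdot,\cdot)$ of $\Sigma$ back
to the left side of \eqref{area}, so $T$ preserves it. The involution
$\lambda\mapsto-\lambda$ conjugates $T$ to $T^{-1}$.

By Lemma~\ref{local}, the first non-zero coefficient in the expansion of an
integral in powers of $\lambda$ is constant. Subtract a constant, extract a
root and take the odd part. This gives an odd integral
$G=\lambda+O(\lambda^3)$. Write the invariant form as
$\rho(s,G)\,G\,dG\wedge ds$, where $\rho$ is even in $G$, and put
$x=\int_0^s\rho\,ds\big/\int_0^1\rho\,ds$. On each level of $G$ the map $T$
preserves $dx$. It is therefore a translation by some $t(G)=2G+\dots$, which is
odd by reversibility.
\end{proof}

Define the \emph{chord map}
$$M(x,t)=P_+(H(x-t/2,t))=P_-(H(x+t/2,t)).$$
It is periodic in $x$ and even in $t$, and
\begin{equation}\label{chord}
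\begin{gathered}
M(x,0)=N(x),\qquad \det(M,M_t,M_x)=J(t),\\
M(x\pm t/2,t)=\mu N(s)\pm\lambda N'(s).
\end{gathered}
\end{equation}
In the rest of the paper the table is integrable.

\section{Continuation of the normal form}

We use the cross theorem of Siciak and Zahariuta \cite{JP}. Let $A\subset D$ and
$B\subset G$ be non-empty open subsets of plane domains. Let $h_A$ be the
largest subharmonic function on $D$ which is at most $1$, and at most $0$ on
$A$; define $h_B$ in the same way. Then a function holomorphic on
$(A\times G)\cup(D\times B)$ extends to $\{h_A(x)+h_B(t)<1\}$ with the same
supremum.

We say that $f_n$ \emph{converges on} an open set $W$ if, on each compact subset
of $W$, the $f_n$ are holomorphic for large $n$ and converge uniformly.

\begin{lemma}\label{hartogs}
{\rm(a)} Let $G$ be a disc. If $f_n$ converges on
$(A\times G)\cup(D\times(G\setminus\R))$, then it converges on $D\times G$.

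{\rm(b)} If $f_n$ converges on the part of a neighbourhood of $0\in\C^2$ where
$\Im a<c|\Im t|$, then it converges near $0$.
\end{lemma}

\begin{proof}
(a) Apply the cross theorem to compact exhaustions. The function $h_B$ tends to
$0$ as $B$ increases to $G\setminus\R$.

(b) For small $\rho$ consider the discs $t\mapsto(a-it^2,t)$, $|t|\le\rho$,
where $|a|<\rho^2$. Their boundaries lie in the given set, and so do the whole
discs when $\Im a<0$. The Cauchy integral over the boundaries gives the
extension.
\end{proof}

The following lemma raises the domain of $H$ by one step.

\begin{lemma}\label{step}
Let $L\ge C$ and $10L\ell\le a\le\infty$. Assume $|\kappa|+|p|\le\Lambda^2$ for
$|\Re x|<a+2\ell$, $|\Im x|<4\ell$. Suppose that a solution $H$ of \eqref{conj}
is holomorphic for $|\Re x|<a$, $-\ell<\Im x<0$, $|t|<r$, and satisfies there
$$|s-x|\le\sigma,\qquad |2\lambda/t-1|\le\delta .$$
Put $\delta_+=\delta+CLr^2\Lambda^2$ and $\sigma_+=\sigma+CL\ell\delta_+$. If
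$r\le c\ell$, $\delta_+\le c$ and $\sigma_+\le\ell$, then $H$ extends to
$$|\Re x|<a-5L\ell,\qquad |\Im x|<\ell,\qquad |t|<(1-2/L)r,$$
with the bounds $\sigma_+,\delta_+$. The constants are absolute.
\end{lemma}

\begin{proof}
Put $D=\{|\Re x|<a-3L\ell,\ -\ell<\Im x<2\ell\}$ and $A=D\cap\{\Im x<0\}$. Put
$G=\{|t|<r\}$ and $B=G\cap\{|\Im t|>|t|/L\}$. For $(x,t)\in D\times B$ there is
an integer $j$ with $|jt|\le3L\ell$ such that $x-jt$ lies in the original
rectangle. Set $H(x,t)=T^jH(x-jt,t)$.

By Lemma~\ref{local}, one iteration changes $2\lambda/t$ by at most
$C|t|^3\Lambda^2/\ell$, and changes $s-x$ by at most $C|t|\delta_+$. So all the
iterates are defined and obey the bounds $\sigma_+,\delta_+$. The result does
not depend on $j$, by \eqref{conj}.

On the asserted domain $h_A<2/3$. Since $G\setminus B$ consists of two thin
sectors, $h_B\le2(|t|/r)^L<1/3$. Apply the cross theorem to $s-x$ and
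$2\lambda/t-1$.
\end{proof}

The lemma is invariant under translations of $x,s$ and under simultaneous
rotations of $x,t,s,\lambda$.

\begin{corollary}\label{paths}
The germ of $H$ along $t=0$ continues along every path in the $x$-plane along
which $N$ continues holomorphically.
\end{corollary}

\begin{proof}
Let $H$ be holomorphic near $\Delta\times\{0\}$, where $\Delta$ is an open disc,
and let $N$ be holomorphic at a boundary point of $\Delta$. For small $\ell$, a
rectangle of size $20L\ell\times\ell$, at distance $\ell/2$ from this point,
lies compactly in $\Delta$. For small $r$, Lemma~\ref{step} extends $H$ past the
point. Thus $H$ extends to every concentric disc in which $N$ is holomorphic.
\end{proof}

\begin{proposition}\label{tame}
$N$ extends holomorphically across every tame point.
\end{proposition}

\begin{proof}
Translate the point to $0$, with the strip lying below it. Fix $L$ with
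$1-2/L\ge(7/8)^{1/4}$, and take any $A\ge5L$. For small $d>0$ put
$d_j=(8/7)^jd$. Apply Lemma~\ref{step} successively at the heights $-d_j$,
beginning at a fixed small depth and ending at $j=1$, with
$$\ell_j=d_j/8,\qquad a_j=Ad_j,\qquad r_j=c\,d\,(d_j/d)^{1/4}.$$
The initial values of $\sigma$ and $\delta$ are $O(d^{3/2})$. We may take
$\Lambda_j^2=\epsilon(d_j)/d_j^2$, where $\epsilon(u)\to0$ as $u\to0$. The
$j$-th step adds $O(\epsilon(d_j)(d/d_j)^{3/2})$ to $\delta$. Summing, we find
throughout that $\delta=o(1)$ and
$$\sigma=O\Big(d^{3/2}+d\sum_j\epsilon(d_j)(d/d_j)^{1/2}\Big)=o(d).$$
So all the steps are allowed when $d$ is small.

Divide $x,t,s,\lambda$ by $d$ and let $d\to0$. As $A$ was arbitrary, $H$
converges to $(x,t/2)$ on $\{-9/8<\Im x<-1\}\times\{|t|<c\}$. The rescaled
$\kappa,p$ converge to $0$ on the lower half-plane. Hence $N$, written in its
frame at $-i$, converges to a parabola there. Also $T$ converges to
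$(s+2\lambda,\lambda)$ wherever $\lambda\ne0$ and both $s$ and $s+2\lambda$ lie
in that half-plane.

For non-real $t$, finitely many iterations of \eqref{conj} now give convergence
of $H$ for $-9/8<\Im x<0$. By Lemma~\ref{hartogs}(a) the same holds for all
$|t|<c$. The two formulas defining $M$ show that, near the origin, $M$ converges
where $\Im x<|\Im t|/2$. By Lemma~\ref{hartogs}(b) it converges near $(0,0)$.
So for small $d$ the function $N=M(\cdot,0)$ is holomorphic at $0$.
\end{proof}

\section{Determination of chords}

Put $M_j(x,t)=M(x+jt,t)$, regarded as germs at a real point $(x_0,0)$. For
$I\subset\Z$, let $\F_I$ be the field generated over $\C$ by the components of
the $M_j$, $j\in I$, and all their partial derivatives. Put $\F=\F_\Z$.

\begin{proposition}\label{algebraic}
If $a<j<b$, then $M_j$ is algebraic over $\F_{\{a,b\}}$.
\end{proposition}

\begin{proof}
We may take $a=0$, $b=n$. A germ of a plane curve defines a reflection: a point
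$P$ on the tangent line at $[Y]$ goes to $2Q(P,Y)Y/Q(Y)-P$. The $m$-jet of this
map is a rational function of $P$ and of the $(m+1)$-jet of the curve at $[Y]$.

For $t\ne0$, the germ $G=M_n\circ M_0^{-1}$ at $P=M_0(x,t)$ is a composition of
$n$ such reflections in arcs of $[N]$. Let $X_m$ be the set of all $n$-tuples of
$(m+1)$-jets of curves whose reflections have a composition defined at $P$, with
the same $m$-jet as $G$. It is given by rational equations in these jets and in
the $m$-jet of $G$. We shall show that for some $m$, and for all $(x,t)$ in a
non-empty open set, the actual tuple is an isolated point of $X_m$.

This is enough. Indeed, the pairs formed by a jet of $G$ and an isolated point
of the corresponding $X_m$ form a constructible set with finite fibres over the
jets of $G$. So the actual jets are algebraic over $\F_{\{0,n\}}$, and hence so
are the $M_j$.

Take $N(x),tN'(x),t^2N''(x)$ as a basis and let $t\to0$. Then $Q$ tends to
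$X_1^2$, the curve tends to the parabola $v=u^2/2$ in the plane $X_1=1$, and the
reflections tend to those of the outer billiard. Points near an isolated zero of
a holomorphic system remain isolated zeros after a small perturbation of the
system. So it suffices to treat this limit.

The outer billiard about $v=u^2/2+\varphi(u)$ has the generating function
$$\frac{u'^3-u^3}6-\frac{(u'-u)^3}{24}
+(u'-u)\,\varphi\Big(\frac{u+u'}2\Big).$$
Put $u_0=x$, $u_n=x+nt$ and $t_j=u_j-u_{j-1}$. Apart from the telescoping cubes,
the generating function of the composition for $\varphi_1,\dots,\varphi_n$ is
the critical value
$$W=\operatorname{crit}\sum_{j=1}^n
\Big(-\frac{t_j^3}{24}+t_j\,\varphi_j\Big(\frac{u_{j-1}+u_j}2\Big)\Big).$$
The composition equals $G$ exactly when $W+nt^3/24$ is constant. Put
$x_j=x+(j-\frac12)t$. The substitution $u_j=x+jt+ty_j$ shows that
\begin{equation}\label{W}
W=t^3\,\Phi\big(t^{i-2}\varphi_j^{(i)}(x_j)\big)
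=-\frac{nt^3}{24}+t\sum_j\varphi_j(x_j)+\dots
\end{equation}
Here $\Phi$ is a universal power series, with finitely many terms of each
degree.

The $x_j$ are pairwise non-proportional linear forms. So their $(m+2)$-th powers
are linearly independent for $m\ge n$. By \eqref{W}, the equations of order
$m+1$ then have injective derivative with respect to the highest unknowns
$\varphi_j^{(m+2)}$. Hence $X_{m+1}\to X_m$ is an embedding of germs at
$\varphi=0$. A decreasing sequence of analytic germs stabilizes. Therefore, if
$\varphi=0$ is isolated in no $X_m$, some non-constant arc lifts to all of them.
This gives formal series $\varphi_j=\sum_{l\ge1}\varepsilon^l\varphi_{j,l}(u)$,
not all zero, for which $W+nt^3/24$ depends only on $\varepsilon$.

All the $\varphi_{j,l}$ are polynomials. Indeed, by induction on $l$ and
\eqref{W}, the sum $\sum_j\varphi_{j,l}(x_j)$ is a polynomial in $x$. Kill it by
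a power of $\partial_x$, and apply
$\prod_{i\ne j}(\partial_t-(i-\frac12)\partial_x)$. This shows that a derivative
of $\varphi_{j,l}$ vanishes. So our identity holds in
$\C[x,t,t^{-1}][[\varepsilon]]$.

Let $e$ be the least order in $\varepsilon$ that occurs, and put
$\psi_j=\varepsilon^e\varphi_{j,e}(x)$. Give $\varepsilon$ weight $2$ and $t$
weight $e$. The terms of lowest weight in \eqref{W} form the critical value of
$\sum(-t_j^3/24+t_j\psi_j)$ under the condition $\sum t_j=nt$, with the $\psi_j$
treated as constants. Its derivative in $t$ equals $n(-t_j^2/8+\psi_j)$ for each
$j$, and it must equal $-nt^2/8$. Hence
$$\sum_j\sqrt{1+8\psi_j/t^2}=n .$$
So all power sums of the $\psi_j$ vanish, and $\psi_j=0$ for all $j$. This is a
contradiction.
\end{proof}

Reversibility turns algebraic dependence into rational dependence.

\begin{proposition}\label{rational}
For every $m$, the components of $M_0$ belong to $\F_{\{|j|\ge m\}}$.
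\end{proposition}

\begin{proof}
Realize the algebraic closure $\overline\F$ by Puiseux series in $t$, which
converge near a generic $x$. Extend to it the automorphisms
$\iota:t\mapsto-t$ and $\tau:x\mapsto x+t$ of $\F$, the first acting on the
roots of $t$. Then $\iota M_j=M_{-j}$ and $\tau M_j=M_{j+1}$.

Suppose the claim is false. By Proposition~\ref{algebraic} and Galois theory,
some automorphism $g$ of $\overline\F$ over $\F_{\{|j|\ge m\}}$ moves $M_0$. It
commutes with differentiation. After conjugating by a power of $\tau$, we may
assume that $g$ fixes $M_j$ for $j\le0$ and for $j\ge n$, while
$M'=gM_1\ne M_1$.

We claim that $M'=M_{-1}$ or $\iota M'=M'$. The pair $M_0,M'$ satisfies the same
differential relations as $M_0,M_1$. So the line $l$ through $[M_0]$ and $[M']$
depends on $(x,t)$ with rank one, and $M'$ is the reflection of $M_0$ in the
envelope of these lines. The limit $l^0(x)$ of $l$ at $t=0$ passes through
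$[N(x)]$, so it is not constant. Near a generic $x$ we therefore have
$l=l^0(y(x,t))$, where $y(x,0)=x$ and $l^0(y)\cdot M(x,t)=0$.

If $(l^0)'\cdot N\not\equiv0$, the implicit function theorem shows that $y$ is
holomorphic and even in $t$. Then $M'$ is even too. Otherwise $l^0$ is the
family of tangents to $[N]$. In that case $y$ is one of the two solutions
$s(x\pm t/2,t)$, and $M'=M_{\pm1}$. This proves the claim.

Put $h=g$ if $M'=M_{-1}$, and $h=\iota g^{-1}\iota^{-1}g$ otherwise. In both
cases $h$ fixes $\F_{\{0\}\cup\{j\ge n\}}$ and $hM_1=M_{-1}$. Since $M_1$ is
algebraic over $\F_{\{0,n\}}$, so is $M_{-1}$. Shifting the indices, we see by
induction that every $M_j$ is algebraic over $\mathcal E=\F_{\{j\ge n\}}$.

But for $i\ge0$ the automorphism $\tau^{-2i}h\tau^{2i}$ fixes $\mathcal E$ and
takes $M_{1-2i}$ to $M_{-1-2i}$. So $M_1$ has infinitely many conjugates over
$\mathcal E$, which is impossible.
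\end{proof}

\begin{proposition}\label{patch}
Let $V=\{|\Re x-x_0|<a,\ 0\le\Im x<Y\}$, and let $I\subset(0,a/3)$ be an
interval of sufficiently small values of $t$. Suppose that $M$ extends
holomorphically to a neighbourhood of $V\times I$. Then, for all but countably
many $t\in I$, it extends meromorphically to a neighbourhood of
$\{0\le\Im x<Y\}\times\{t\}$.
\end{proposition}

\begin{proof}
Work near some $t_0\in I$, and choose $n$ with $|nt_0-1|\le t_0/2$. By
periodicity, both $M_0$ and $M_n$ are holomorphic on the part $V'$ of $V$ where
$|\Re x-x_0|<2t_0$. By Proposition~\ref{algebraic}, the components of
$M_1,\dots,M_{n-1}$ satisfy polynomial equations whose coefficients are
holomorphic there. Let $\Delta\not\equiv0$ be the product of their leading
coefficients and discriminants. Take $t$ irrational with
$\Delta(\cdot,t)\not\equiv0$.

Let $y$ be the largest height up to which $M$ extends meromorphically for this
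$t$, and suppose $y<Y$. The sets $V'+jt$, $0\le j\le n$, cover the line
$\Im x=y$ modulo $1$. Hence $M$ extends across this line except at a set which
is finite modulo $1$. Let $x_*$ belong to this set. As $t$ is irrational,
$x_*+jt$ does not belong to it for large $|j|$. So these $M_j$ are meromorphic
at $(x_*,t)$, and by Proposition~\ref{rational} so is $M$. Thus the exceptional
set is empty, contrary to the choice of $y$.
\end{proof}

\begin{corollary}\label{mero}
If $R<\infty$ and $N$ extends holomorphically across one boundary point, then
$M$ is meromorphic near $\{|\Im x|\le R\}\times\{0\}$.
\end{corollary}

\begin{proof}
By Corollary~\ref{paths}, Proposition~\ref{patch} applies with some $Y>R$ and
all small $t>0$. For small complex $t$, let $y(t)$ be the largest height such
that $M$ is meromorphic near $\{0\le\Im x<y(t)\}\times\{t\}$. Domains of
meromorphy are pseudoconvex, so this radius is superharmonic or identically
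infinite (theorem of Hartogs and E.~E.~Levi, see \cite{Siu}). We have
$y(t)\ge Y$ on a segment ending at $0$, apart from a countable set. Such a set
is not thin at $0$. Hence $y(0)\ge Y$.
\end{proof}

\section{Proof of rigidity for tables with a pole}

In this section $R<\infty$ and there is a tame point. By
Proposition~\ref{tame} and Corollary~\ref{mero}, $M$ is meromorphic near the
closed strip at $t=0$. By the definition of $R$, the curve $N$ has a pole on the
line $\Im x=R$.

\begin{lemma}\label{pole}
At every such pole $x_*$ we have $N(2x_*-x)=-N(x)$, and the corresponding branch
of $[N]$ is smooth and has no inflection.
\end{lemma}

Let us finish the proof assuming the lemma. The symmetries about $x_*$ and
$\bar x_*$ extend $N$ to an elliptic function with periods $1$ and $4iR$. All
its poles are images of poles on the lines $\Im x=\pm R$. Away from the poles,
$\det(N,N',N'')=1$. So $[N]$ is an irreducible algebraic curve whose branches
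are all smooth and free of inflections. The Wronskian of a plane curve of degree
$d$ and genus $g$ has $3d+6g-6$ zeros. Hence $d=2$.

\begin{proof}[Proof of Lemma \ref{pole}]
Move $x_*$ to $0$. Choose a complex basis in which $N_i=x^{a_i}(1+O(x))$ with
distinct integers $a_i$. The Wronskian gives $\sum a_i=3$, and Cramer's rule in
\eqref{ode} gives $\kappa,p=O(x^{-2})$.

\emph{The homogeneous model.}
Write $H=\sum(s_j,\lambda_j)t^j$. By Lemma~\ref{local}, the coefficient of
$\lambda^j$ in $T-(s+2\lambda,\lambda)$ is $O(|s|^{1-j})$. Equation
\eqref{conj} expresses $\lambda_j'$, and then $s_{j-1}'$, through earlier
coefficients. By induction, $s_j,\lambda_j=O(|x|^{1-j})$ in sectors below $0$.
So the coefficient of $t^j$ in the $i$-th component $M^i$ of $M$ has order at
least $a_i-j$.

The meromorphic germ $x^{-a_i}M^i(x,x\theta)$ is thus a formal power series in
$(x,\theta)$, and is therefore holomorphic. It follows that
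$\varepsilon^{-a_i}M^i(\varepsilon x,\varepsilon t)$ converges, as
$\varepsilon\to0$, to a homogeneous rational function of degree $a_i$. The
convergence holds off finitely many lines through the origin, none of which is
$t=0$.

The rescaled curve tends to $(x^{a_1},x^{a_2},x^{a_3})$. The Gram matrix of its
frame stays bounded. So the rescaled $Q$ tends to a form which contains only
monomials $X_iX_j$ with $a_i+a_j=0$, and which equals $1$ on the limit curve.
The relations \eqref{chord} pass to the limit, with $J$ a non-zero multiple of
$t$. Set $t=1$, write $f_\pm(x)=f(x\pm\frac12)$, and put $\eta=\lambda/s$. There
are two cases. In both, $m\ge1$, and $u,v$ are rational functions with
$u\sim x^{-m}$ at infinity.

\emph{Case 1: the exponents are $(-m,0,m+3)$ and $Q=X_2^2$.}
Here $M=(u,1,v)$, and \eqref{chord} reads
$$u_\pm=s^{-m}(1\mp m\eta),\qquad v_\pm=s^{m+3}(1\pm(m+3)\eta),$$
$$muv'+(m+3)u'v=\mathrm{const}\ne0 .$$
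Choose $x_1$ at which $u_+$ has a pole and $u_-$ does not. There the rational
function $s^{-m}=(u_++u_-)/2$ has a pole, and $\eta\to-1/m$. Hence $v_-$
vanishes to the same order as $s^{m+3}$, which is greater than $1$. This
contradicts the last equation.

\emph{Case 2: the exponents are $(-m,m,3)$, $m\ne3$, and $Q=X_1X_2$.}
Here $M=(u,1/u,v)$. With $w=\mu-m\eta$ we have
$$u_\pm=s^{-m}w^{\pm1},\qquad
2v_-=s^3\big((1+3/m)w+(1-3/m)w^{-1}\big),$$
$$mv'+3vu'/u=\mathrm{const}\ne0 .$$
Choose $x_1$ at which $u_+$ has a zero or a pole and $u_-$ has neither. By the
last equation, $v_-$ is regular at $x_1$ and has at most a simple zero. Since
$s^{-2m}=u_+u_-$, the function $s$ tends to $0$ or $\infty$, and
$w\asymp s^{-m}$. If $s\to\infty$, then $v_-\asymp s^{3+m}$, which is
impossible. So $s\to0$ and $v_-\asymp s^{3-m}$. Hence $m<3$, and $s^{3-m}$ has
order $1$ at $x_1$.

Suppose $m=2$. Then $s^2w=1/u_-$ and $w^2=u_+/u_-$ are rational. The formula for
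$v_-$ shows that $s^3w$ is rational, and therefore so is $s$. All zeros and
poles of $u_+u_-=s^{-4}$ now have orders divisible by $4$. By induction along
each class modulo $\Z$, the same holds for $u$. This contradicts $u\sim x^{-2}$.
So $m=1$, and the rational function $s^2$ has a simple zero at $x_1$.

\emph{Return to the table.}
The exponents are $(-1,1,3)$. In a suitable local coordinate $y$,
$$N_2/N_1=y^2,\qquad N_3/N_1=g(y^2)+y\,h(y^2),\qquad g(z)=z^2+\dots$$
Let $(1:Z:W)=[M(x+t/2,t)+M(x-t/2,t)]$. By \eqref{chord}, the meromorphic
functions $Z,W$ satisfy
$$(W-g(Z))^2=Z\,h(Z)^2 .$$
This identity persists along any path from $t=0$ on which $Z$ stays small. Now
$\varepsilon^{-2}Z(\varepsilon x,\varepsilon t)$ converges to the function $s^2$
of the model. So the identity holds on a small loop about $\varepsilon x_1$ in
the line $t=\varepsilon$, along which $Z$ is small and has winding number $1$.
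If $h\not\equiv0$, then $Z$ is a square on this loop, which is impossible.
Hence $h\equiv0$.

So the branch is the graph of $g$, and $[N]$ is invariant under an involution
$\jmath(x)=-x+\dots$ of the parameter. From $Q(N)=1$ and the leading term we get
$N\circ\jmath=-N$. Taking Wronskians gives $\jmath'^3=-1$, and so
$\jmath(x)=-x$.
\end{proof}

\section{Proof of rigidity for entire tables}

Now let $R=\infty$. If $\kappa$ and $p$ are constant, then $[N]$ is a conic by
\eqref{ode}. We assume that they are not both constant and obtain a
contradiction. Near points where they are very large the table is almost a
conic, and $H$ can be computed asymptotically. We shall find that it branches,
contrary to Proposition~\ref{patch}.

\subsection*{Choice of the points}
We use the Wiman--Valiron method \cite{Ha}. Let $m(y)$ be the logarithm of the
maximum of $\max(|\kappa|,|p|)$ on $\Im x=y$. It is even, convex and
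non-constant. There are $y_n\to\infty$, $\nu_n\ge c$ and $A_n\to\infty$, with
$\nu_n^{0.1}\le A_n\le\nu_ny_n/2$, such that
\begin{equation}\label{WV}
m(y_n+h)=m(y_n)+\nu_nh+o(1)\qquad\text{for }|h|\le A_n/\nu_n .
\end{equation}
This is clear if the right derivative $\nu(y)$ of $m$ is bounded. Otherwise use
Borel's lemma: outside a set of finite measure,
$|\nu(y\pm\nu^{-0.9})-\nu(y)|\le\nu(y)^{0.2}$. Put $\Lambda_n=e^{m(y_n)/2}$. By
\eqref{WV}, $\Lambda_n$ exceeds every power of $\nu_n$. We drop the index $n$
from $y,\nu,\Lambda$.

Let $x_n$ be a maximum point at height $y$. The functions
$\Lambda^{-2}e^{i\xi}(\kappa,p)(x_n+\xi/\nu)$ are bounded by $1+o(1)$ on
expanding strips. So a subsequence converges to a constant
$(\kappa_0,p_0)\ne0$. The second equation in \eqref{ode} gives
$p_0^2(\kappa_0-p_0)=0$. After a real shift of $x_n$, we may assume that
$\kappa_0=1$ and $p_0\in\{0,1\}$. Introduce the variables
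$$x=x_n+\xi/\nu,\quad s=x_n+z/\nu,\quad t=\tau/\Lambda,\quad
\lambda=l/\Lambda,\qquad \zeta=\tau e^{-i\xi/2}.$$

\subsection*{The limit}
Put $\ell=1/\nu$ and $w_j=\exp(m(y-(j-5)\ell)-m(y))$ for $1\le j\le y/\ell$. We
have $w_j\le Ce^{-j}$ for $j\le A_n$. For larger $j$, convexity shows that $w_j$
keeps decreasing by a factor $e^{-c\ell}$ per step, down to a fixed height. The
remaining $O(\nu)$ terms are $O(\Lambda^{-2})$. Hence $\sum w_j^{1/8}\le C$.

Apply Lemma~\ref{step} successively at the heights $y-j\ell$, with $a=\infty$,
with $L_j=L\,w_j^{-1/8}$ for a large fixed $L$, and with initial radius
$2c/\Lambda$. The radius loses at most a factor $2$ in total. After step $j$ we
have $\delta\le Cc^2w_j^{3/4}$ and $\sigma\le Cc^2\ell$. So $H$ is holomorphic
for $0\le\Im x<y$, $|t|<c/\Lambda$. The same argument works for smaller $c$, and
with $y+\eta\ell$ in place of $y$ for any fixed real $\eta$. Therefore the
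rescaled $H$ is a normal family on $|\zeta|<c$, and each limit satisfies
$z-\xi=O(|\zeta|^2)$ and $2l/\tau=1+O(|\zeta|^2)$.

Put $\omega=e^{-iz/2}$ and $\theta=\omega\tau z_\xi$. By \eqref{conj} and
\eqref{frozen}, a limit satisfies $\tan(\theta/2)=\omega l/\mu$ and
$\mu^2+p_0\omega^2l^2=1$. Define $b$ by $\theta=\Theta(b)$, where
$$\Theta(b)=2\arctan(b/2)\ \ \text{if }p_0=0,\qquad
\Theta(b)=4\arcsin(b/4)\ \ \text{if }p_0=1 .$$
In both cases $l\,dl/\mu=b\,db/(4\omega^2)$ at fixed $z$. So \eqref{area}
becomes $\Theta(b)\,b\,\partial_\tau b=\omega^3\tau^2$ at fixed $z$. Integrating
gives
$$\omega\tau=w(b),\qquad w(b)^3=3\int_0^b\Theta(u)\,u\,du,\qquad w(b)\sim b .$$
At fixed $\tau$ we have $d\xi=w\,dz/\Theta$ and $dz=2i\,dw/w$. Hence
\begin{equation}\label{chi}
z_\xi=\frac{\Theta(b)}{w(b)},\qquad \zeta=\chi(b),\qquad
\text{where }\ \frac{b\chi'}{\chi}=\frac{b^2}{w^2},\quad \chi(b)\sim b .
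\end{equation}
In particular the limit is unique.

Let $\pm b_0$ be the singular points of $\Theta$, so that $b_0=2i$ or $b_0=4$,
and put $v=(b/b_0)^2$. The function $\Theta(b)/b$ is an average of the functions
$1/(1-av)$, $0\le a\le1$. The same is then true of $w^3/b^3$. For $|v|\le1$ the
latter thus has positive real part, and its imaginary part has the sign of
$\Im v$. By \eqref{chi}, $\chi$ is starlike, hence univalent, in $|b|\le|b_0|$.
On the boundary circle, $|\chi|$ attains its minimum $\rho$ exactly at $\pm b_0$.

Consequently the limit is holomorphic for $|\zeta|\le\rho$, except at
$\zeta=\pm\zeta_0$, where $\zeta_0=\chi(b_0)$. The derivative $\chi'$ has a
non-zero limit at $b_0$, also on the adjacent sheets. So $b$ continues around
$\zeta_0$. One small turn of $\zeta$ about $\zeta_0$ changes $b$ by
$o(|b-b_0|)$, and changes $w$ by $O(|b-b_0|\log|b-b_0|^{-1})$. It replaces
$\Theta$ by $\Theta\pm2\pi+o(1)$ in the first case. In the second case it
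asymptotically reverses the sign of $\Theta-2\pi$, a quantity of order
$|b-b_0|^{1/2}$. Thus in both cases \emph{$z_\xi^6$ is branched at $\zeta_0$}.

\subsection*{Propagation of convergence}
Suppose that the limit continues holomorphically, with $l\ne0$, along a segment
$\{(\xi+u\tau,\tau):u_1\le u\le u_2\}$. We claim that convergence of $H$ near
one end implies convergence near the whole segment. Indeed, in units of
$1/\Lambda$ the coefficients are constant up to $O(\nu/\Lambda)$. The solution
\eqref{frozen} is non-degenerate for $l\ne0$. So one iteration of the
corresponding branch of $T$ changes $(z,l,\mu)$ by $O(\nu/\Lambda)$. Hence
$c\Lambda/\nu$ iterations are defined and give a bounded extension of $H$, with
$c$ uniform along the segment. Vitali's theorem identifies its limit, and we
repeat the argument.

Along such a segment $\log|\zeta|$ changes by $u\Im\tau/2$. So for non-real
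$\tau$ we get convergence for all $|\zeta|<\rho$. By Lemma~\ref{hartogs}(a), in
the coordinates $(\log\zeta,\tau)$, the same holds for all $\tau$ near $1$.

Now take $\zeta_1\ne\pm\zeta_0$ with $|\zeta_1|=\rho$. Near $(\zeta_1,1)$, short
segments give convergence where $\log|\zeta/\zeta_1|<c|\Im\tau|$. By
Lemma~\ref{hartogs}(b), $H$ converges in a full neighbourhood of $(\zeta_1,1)$.

\subsection*{The contradiction}
Choose two such points $\zeta_1,\zeta_2$ close to $\zeta_0$, on opposite sides
of it, and fix a large $n$. Then $M$ is holomorphic in a vertical rectangle, of
width comparable to $1/\nu\gg t$, which goes from the real axis to above the
point $\zeta_1$. By Proposition~\ref{patch}, for most real $\tau$ near $1$, $M$
is meromorphic in the whole strip up to a height where $|\zeta|=\rho+\eta$. Here
$\eta>0$ does not depend on $n$. Put $Y=M(x+t/2,t)+M(x-t/2,t)=2\mu N(s)$. Then
$$s_x^6=\det(Y,Y_x,Y_{xx})^2/Q(Y)^3$$
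is single-valued in that strip, up to an error $O(t)$ in the height.

For real $\tau$, the arc of the circle $|\zeta|=\rho+\eta/2$ from $\zeta_1$ to
$\zeta_2$ is a horizontal segment, so $H$ converges along it. We return to the
starting point through $|\zeta|<\rho$. This gives a loop about $\zeta_0$ along
which $s_x^6$ converges to $z_\xi^6$. The first function is single-valued and
the second is not. This contradiction shows that $\kappa,p$ are constant, and
completes the proof of Theorem~\ref{general}.

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{finite}]
Suppose $\gamma$ is not an ellipse. By Theorem~\ref{general}, $R<\infty$ and
$[N]$ continues across no boundary point. The dual curve gives a holomorphic map
$[Y]:X\to\C P^2$. Locally $[Y]=[N(x)]$ for a function $x$ on $X$ satisfying
$$dx^6=\det(Y,dY,d^2Y)^2/Q(Y)^3 .$$
Let $X^0$ be the complement of the zeros and poles of this differential and of
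the zeros of $Q(Y)$. Then $x$ continues along all paths in $X^0$, as a local
coordinate. It never reaches the boundary of the strip, since $[Y]$ would then
continue $[N]$.

Two branches of $x$ differ by a Euclidean motion which preserves a germ of
$[N]$. As the boundary is natural, this motion preserves the strip. So
$(\Im x)^2$ is a single-valued, bounded, non-constant subharmonic function on
$X^0$. It extends over the isolated points to the compact surface, which is
impossible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stable}]
The limit table is integrable. By \cite[Theorem 1.1]{O1}, a smooth planar table
of positive curvature is an ellipse if a neighbourhood of the boundary of its
phase cylinder is foliated by essential invariant curves. So in either case
$\gamma$ is a non-circular ellipse. By Section 6 its strip is finite. By the
preceding proof its boundary is not natural. By Corollary~\ref{mero}, $N$ is
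meromorphic near the closed strip and has a pole.

The construction in Lemma~\ref{normal} shows that $(N_n,H_n)$ converges to
$(N,H)$ near $\R\times\{0\}$. We claim that this convergence propagates along
every path on which $N$ is holomorphic. Suppose it holds over a disc, and let
$N$ be holomorphic at a boundary point of the disc. The proof of
Proposition~\ref{tame} uses bounds on $\kappa,p$ only on compact parts of the
disc. It therefore applies to the tables $N_n$ when $d\to0$ and $n\to\infty$
fast enough in terms of $d$. So for some fixed $d$, all $N_n$ with large $n$
extend boundedly to a fixed neighbourhood of the point. By Lemma~\ref{step} so
do the $H_n$, and Vitali's theorem proves the claim.

Take a path from the real axis which ends with a small circle about a pole of
$N$. For large $n$, the curve $N_n$ continues along this path. If $\gamma_n$ is
not an ellipse, its strip has a natural boundary and so contains the path. Then
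$N_n$ is holomorphic inside the circle. Since $N_n\to N$ uniformly on the
circle, this can happen only for finitely many $n$.
\end{proof}

\end{document}
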